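# Differentially private $k$-means with optimal additive error via fractional swaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the additive error of differentially private Euclidean $k$-means up to a constant factor. For data of diameter $\Delta$ in dimension $d\ge3$, with $\delta$ polynomially small or zero, the optimal error at any sufficiently large constant approximation ratio is
$$\Theta\Big(\Delta^2k^{1-2/d}\min\{d,\sqrt{d\log(1/\delta)}\}/\epsilon\Big).$$
This does not depend on the number of points, and it is attained in polynomial time. For $d=\Omega(\log k)$ we attain it with ratio $4+\alpha$. The best earlier ratio with error even nearly linear in $k$ was above $15$. We also show that any non-private approximation algorithm can be made private, with almost the same ratio, at an error of $\tilde O(k\sqrt d+k^{5/2})$.

## 1 Introduction

The $k$-means problem asks for $k$ centers minimizing the total squared distance from a set of data points to their nearest centers. When the points describe people, one wants the centers to be differentially private. A private algorithm cannot reproduce an instance of cost zero, so its guarantee has two parts: an approximation ratio and an additive error.

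Chaturvedi, Nguyen and Xu [6] obtained a constant ratio with additive error
$$O\Big(\Delta^2\big(k\log^2n\log(1/\delta)+k\sqrt{d\log(1/\delta)}\big)/\epsilon\Big)$$
on $n$ points. Later algorithms with error nearly linear in $k$ still have a large ratio and factors of $\log n$. Those with a small ratio pay a large power of $k$.

**Question:** What is the exact order of the additive error, and can it be attained with a ratio close to the non-private one?

### 1.1 Related work

Let $w$ be the ratio of a polynomial-time non-private algorithm. The best value we know of is $11/3+\alpha$ [4], which improves the LP rounding of Byrka et al. [3] with ratio $4+\alpha$.

Ghazi, Kumar and Manurangsi [11] achieve ratio $w+\alpha$ privately, but the exponent of $k$ in their error grows as $\alpha\to0$; see also [8]. In time exponential in $k$ they achieve ratio $1+\alpha$ with error $\tilde O(k\sqrt d+k^2)$. Andersson, Aryanfard, Chaturvedi and Henzinger [1] achieve ratio $4w+1+\alpha$ with nearly linear error, even on dynamic streams. Peter, Tsfadia and Ullman [19] prove a lower bound of $\tilde\Omega(k\sqrt d)$ for $d=\Omega(\log k)$.

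| Reference | Ratio | Additive error |
|---|---|---|
| [6] | $O(1)$ | $O(k\log^2n\log(1/\delta)+k\sqrt{d\log(1/\delta)})$ |
| [1] | $4w+1+\alpha$ | $\tilde O(k\sqrt{d\log(1/\delta)})$ |
| **Theorem 1.1** | $4+\alpha$ | $O(k\log k+k\sqrt{d\log(1/\delta)})$ |
| [11], [8] | $w+\alpha$ | $\tilde O(k^{O_\alpha(1)}+k\sqrt d)$ |
| **Theorem 1.5** | $w+\alpha$ | $\tilde O(k^{5/2}+k\sqrt d)$ |

*Table 1: Polynomial-time algorithms. The factor $\Delta^2/\epsilon$ is omitted.*

### 1.2 Contributions

Throughout, $k\ge2$, $0<\epsilon\le1$, $0\le\delta\le1/2$, and
$$\xi=\min\{d,\sqrt{d\ln(1/\delta)}\},$$
so that $\xi=d$ for pure privacy. Costs are bounded in expectation, as in the final utility theorem of [6].

Call $\rho$ *admissible* if the standard LP relaxation can be rounded, non-privately, with loss $\rho$ and a constant number of extra centers (Definition 2.1). By [3], every $\rho>4$ is admissible.

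**Theorem 1.1.** Fix an admissible $\rho$ and $\alpha>0$. There is an $(\epsilon,\delta)$-differentially private algorithm that runs in expected polynomial time and returns $k$ centers of expected cost at most
$$(\rho+\alpha)\,\mathrm{OPT}+O_{\rho,\alpha}\big(\Delta^2k(\xi+\log k)/\epsilon\big).$$
In expected time $k^{O_\alpha(k)}\mathrm{poly}(n,d)$, the same error is attained with ratio $1+\alpha$.

Below dimension $\log k$, the error can be made smaller.

**Theorem 1.2.** For $3\le d\le\log_2k$ there is a polynomial-time $(\epsilon,0)$-differentially private algorithm with expected cost $O(\mathrm{OPT})+O(\Delta^2k^{1-2/d}d/\epsilon)$.

**Theorem 1.3.** Let $w\ge1$, $\delta\le\epsilon^2/(100d)$ and $n\ge k\xi/\epsilon$. Suppose an $(\epsilon,\delta)$-differentially private algorithm has expected cost at most $w\,\mathrm{OPT}+\mathcal E$ on all datasets of at most $n$ points. Then $\mathcal E=\Omega_w(\Delta^2k^{1-2/d}\xi/\epsilon)$.

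**Corollary 1.4.** Let $d\ge3$, $\delta\le\min\{1/k,\epsilon^2/(100d)\}$ and $n\ge k\xi/\epsilon$. For every sufficiently large constant ratio, the optimal additive error is $\Theta(\Delta^2k^{1-2/d}\xi/\epsilon)$. If $d=\Omega(\log k)$, this holds for every constant ratio greater than $1$.

Indeed, if $d\le\log_2k$ then $\xi=\Theta(d)$ and Theorem 1.2 applies. If $d=\Omega(\log k)$ then $k^{2/d}=O(1)$ and $\log k=O(\xi)$, and Theorem 1.1 applies.

The last result needs no LP.

**Theorem 1.5.** Suppose weighted $k$-means has a polynomial-time $w$-approximation, and let $\alpha,\delta>0$. There is an $(\epsilon,\delta)$-differentially private algorithm that runs in time $\mathrm{poly}(n,k,d,\log(1/\delta))$ and has expected cost at most
$$(w+\alpha)\,\mathrm{OPT}+O_{w,\alpha}\Big(\Delta^2\big(k\xi+k^{5/2}\log^{7/2}(k\log n)\sqrt{\log(1/\delta)}\big)/\epsilon\Big).$$

We do not know whether $k^{5/2}$ can be lowered to $k$ for an arbitrary non-private algorithm. We also do not determine the optimal error for $d\le2$.

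**Techniques.** The algorithms of [1, 6] move the data to a private set of points and cluster the result, and this movement inflates the ratio. We instead compute a private *fractional* solution of cost nearly $\mathrm{OPT}$, and round it without looking at the data.

It suffices to improve a given solution $S$ while losing a small fraction of its cost. Repeating this with geometrically increasing privacy budgets removes the dependence on $n$. After one Lloyd step, $S$ is near-optimal up to a swap that closes $m$ centers, for some $m$, and opens a constant fraction fewer. We find a fractional version of this swap by multiplicative weights. Each round makes $O(m)$ private choices, and $O(k/m)$ rounds suffice, so the error is linear in $k$ for every $m$. The centers saved by the swap pay for the extra centers that the rounding opens.

## 2 Preliminaries

### 2.1 Objective function

We scale so that $\Delta=1$. The dataset $D$ is a multiset of at most $n$ points in $\mathbb B=B(0,1/2)\subset\mathbb R^d$, where $n$ is public. Centers are kept in $\mathbb B$ by projection, and solutions are padded with duplicates to lists of length $k$. We write $\|x-S\|=\min_{s\in S}\|x-s\|$ and $f(S)=\sum_{x\in D}\|x-S\|^2$. The mean of $V$ is $\mu(V)$. Serving $V$ from $s$ instead of $\mu(V)$ costs exactly $|V|\,\|s-\mu(V)\|^2$ more. We assume real arithmetic.

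We fix a sufficiently small constant $\beta\le1/400$, and in the upper bounds assume $n\ge1/\beta$. Constants in $O(\cdot)$ may depend on $\rho$ or $w$, but only those in $O_\beta(\cdot)$ depend on $\beta$. We often use
$$(a+b)^2\le(1+\beta)a^2+2b^2/\beta.\tag{1}$$

For $r\le R$, a grid gives an explicit $r$-net of $B(c,R)\cap\mathbb B$ with at most $(C_0R/r)^d$ points, where $C_0$ is absolute. Let $J=\lceil\log_2n\rceil$. For a solution $C$, let $X(C)$ consist of $C$ and a $\beta2^{-j-1}$-net of $B(c,2^{-j})\cap\mathbb B$ for every $c\in C$ and $0\le j\le J$. Then
$$\|x-X(C)\|\le\beta\|x-C\|+1/n\qquad\text{for all }x\in\mathbb B.\tag{2}$$

A *fractional solution* is a finitely supported measure $y$ on $\mathbb B$ of mass at least $1$. In the standard LP, a point $x$ connects to its nearest unit of mass, at cost
$$\ell_x(y)=\int_0^1\big(1-y(B(x,\sqrt t))\big)_+\,dt.$$
By Minkowski's inequality, $\sqrt{\ell_x(y)}$ is $1$-Lipschitz in $x$.

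**Definition 2.1.** A number $\rho\ge1$ is *admissible* if there are a constant $c_0$ and a randomized polynomial-time algorithm with the following property. Given a multiset $X$, an integer $h$ and a fractional solution $y$ of mass at most $h$, it returns at most $h+c_0$ centers whose expected cost on $X$ is at most $\rho\sum_{x\in X}\ell_x(y)$.

For every $\gamma>0$, the Euclidean rounding of [3] has expected cost at most $4+O(\gamma)$ times the fractional cost, and opens $h+O_\gamma(1)$ centers with probability $1-O(\gamma)$. Repeating it until the count is met shows that every $\rho>4$ is admissible.

### 2.2 Differential privacy

An algorithm $M$ is $(\epsilon,\delta)$-DP if $\Pr[M(D)\in Q]\le e^\epsilon\Pr[M(D')\in Q]+\delta$ for all events $Q$ and all $D,D'$ that differ by adding or removing one point. We write $\epsilon$-DP when $\delta=0$. We use the Laplace, Gaussian and exponential mechanisms, group privacy, and basic, parallel and advanced composition [9]. We also need two later results.

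**Lemma 2.2 (Ghazi et al. [10]).** Suppose $\Pr[M(D+x)=o]\le2\Pr[M(D)=o]$ for all $D,x,o$. Then keeping each point independently with probability $1-e^{-\epsilon}$ and applying $M$ is $\epsilon$-DP.

**Lemma 2.3 (Liu and Talwar [16]).** Let $M$ be $\epsilon$-DP and return a candidate with a score. Run $M$ repeatedly, stopping after each run with a fixed probability. Returning the best-scoring candidate is $3\epsilon$-DP.

### 2.3 Private averaging

**Lemma 2.4.** Let a public partition of $\mathbb B$ split $D$ into $V_1,\dots,V_k$. There is an $(\epsilon,\delta)$-DP algorithm returning $c_1,\dots,c_k\in\mathbb B$ with $\mathbb E\sum_i|V_i|\,\|c_i-\mu(V_i)\|^2=O(k\xi/\epsilon)$.

*Proof.* For each part $V$, release $\tilde n=|V|+\zeta_0$ with $\zeta_0\sim\mathrm{Lap}(2/\epsilon)$, and $\tilde s=\sum_{x\in V}x+\zeta$. Here $\zeta$ has density proportional to $e^{-\epsilon\|\zeta\|/2}$ or is Gaussian noise for $(\epsilon/2,\delta)$, whichever is smaller in expected norm. Thus $\mathbb E\|\zeta\|=O(\xi/\epsilon)$.

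Let $c$ minimize $\|\tilde nc-\tilde s\|$ over $\mathbb B$. The point $\mu(V)$ achieves at most $|\zeta_0|+\|\zeta\|$, so $|V|\,\|c-\mu(V)\|\le3|\zeta_0|+2\|\zeta\|$. Since $\|c-\mu(V)\|\le1$, the claim follows. ∎

### 2.4 Other technical tools

The next algorithm is the repeated exponential mechanism of Gupta et al. [12], made purely private as in [10].

**Lemma 2.5 (Private greedy).** Let $\mathcal N$ be a public finite set. Let each point $x$ determine a monotone function $g_x$ from multisets over $\mathcal N$ to $[0,1]$, with $g_x(\emptyset)=0$ and with $g_x(U+s)-g_x(U)$ nonincreasing in $U$. Put $G=\sum_{x\in D}g_x$. There is an $\epsilon$-DP algorithm returning a multiset $U$ of a prescribed size $m$ such that, for every set $U^*\subset\mathcal N$ with $|U^*|\le m$ and every $\eta\in(0,1]$,
$$\mathbb E\,G(U)\ge e^{-\eta}\,\mathbb E\big[G(U+U^*)-G(U)\big]-O\Big(\frac{m\log(2+|\mathcal N|/m)}{\eta\epsilon}\Big).$$

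*Proof.* Subsample at rate $p=1-e^{-\epsilon}$, and let primes denote sums over the subsample. Starting from $U=\emptyset$, add $m$ elements, choosing $s$ each time with probability proportional to $2^{G'(U+s)-G'(U)}$. Adding $x$ to the subsample multiplies the product of the numerators by $2^{g_x(U)}\le2$ and does not decrease any denominator. So Lemma 2.2 gives privacy.

Let $H(U)=G(U+U^*)-G(U)$ and $\lambda=m\ln(e+e|\mathcal N|/m)$. By the Gibbs variational principle, the expected gain of a step is at least the average gain over any $m'=\min\{m,|\mathcal N|\}$ elements, minus $\log_2(|\mathcal N|/m')$. Take these elements to include $U^*$. By diminishing returns, their average gain is at least $H'(U)/m$ for the final $U$. Summing over the steps gives $\mathbb EG'(U)\ge\mathbb EH'(U)-2\lambda$.

For each fixed $U$,
$$\mathbb Ee^{\eta G'(U)}\le e^{p(e^\eta-1)G(U)},\qquad \mathbb Ee^{-\eta H'(U)}\le e^{-p(1-e^{-\eta})H(U)}.$$
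There are at most $e^\lambda$ multisets, and $\mathbb E\max_UY_U\le\lambda$ whenever every $\mathbb Ee^{Y_U}\le1$. Hence
$$p(1-e^{-\eta})\,\mathbb EH(U)-\lambda\le\eta\,\mathbb EH'(U)\le\eta\,\mathbb EG'(U)+2\lambda\le p(e^\eta-1)\,\mathbb EG(U)+3\lambda.$$
Divide by $p(e^\eta-1)\ge\epsilon\eta/2$. ∎

Call an error bound $\mathcal E(\epsilon,\delta)$ *regular* if $\mathcal E\ge1/\epsilon$ and $\mathcal E(\epsilon/2,\delta/2)\le4\mathcal E(\epsilon,\delta)$. All our upper bounds are regular.

**Lemma 2.6 (Iteration).** Let $\mathcal E$ be regular and $\gamma\le1/8$. Suppose that for all $\epsilon,\delta$ an $(\epsilon,\delta)$-DP procedure maps any public solution $S$ to a solution $S'$ with
$$\mathbb E\min\{f(S),f(S')\}\le a\,\mathrm{OPT}+\gamma f(S)+\mathcal E(\epsilon,\delta).$$
Then $J$ calls give an $(\epsilon,\delta)$-DP algorithm of expected cost at most $\frac a{1-\gamma}\mathrm{OPT}+O(\mathcal E(\epsilon,\delta))$.

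*Proof.* Start from any $S_J$. For $t=J,\dots,1$, apply the procedure to $S_t$ with parameters $2^{-t-1}(\epsilon,\delta)$. Let $S_{t-1}$ be its output $S'$ if $f(S')-f(S_t)+\mathrm{Lap}(2^{t+1}/\epsilon)<0$, and $S_t$ otherwise. The budgets sum to at most $(\epsilon,\delta)$, and
$$\mathbb Ef(S_{t-1})\le a\,\mathrm{OPT}+\gamma\,\mathbb Ef(S_t)+O(4^t\mathcal E).$$
Unroll this, using $\sum_t\gamma^{t-1}4^t\le8$ and $\gamma^Jf(S_J)\le1$. ∎

## 3 Lower bounds

We use fingerprinting [2], with the Beta prior and the replication of points due to Steinke and Ullman [20, 21]. As in [19], we plant $k$ independent clusters that are tight enough to defeat the ratio $w$.

*Proof of Theorem 1.3.* Let $r=k^{-1/d}/24$. By a volume argument there are points $z_1,\dots,z_k\in B(0,1/4)$ whose open balls of radius $3r$ are disjoint. Put $a=1/(200w)$ and $c=(a/2C_1)^2$, where $C_1\ge1$ is the absolute constant in (4) below.

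**Case $d\ge1/c$.** Let
$$\lambda=\min\{\tfrac14\ln(1/\delta),\,cd\}\ge1,\qquad g=\lfloor\lambda/\epsilon\rfloor,\qquad h=\lfloor\sqrt{cd/\lambda}\rfloor.$$
Independently for each $j$, draw $p\in[-1,1]^d$ with independent coordinates $(1+p_l)/2\sim\mathrm{Beta}(a,a)$. Then draw $X_1,\dots,X_h\in\{\pm1\}^d$ independently from the product distribution of mean $p$. Put $g$ copies of each point $z_j+rX_i/\sqrt d$ in the dataset. It has $kgh\le k\xi/\epsilon$ points.

For the rest of this case, inner products and squared norms are divided by $d$. Then
$$\mathbb E\|X_i-p\|^2=1-\mathbb E\|p\|^2=\frac{2a}{2a+1}\le2a,$$
so $w\,\mathbb E\,\mathrm{OPT}\le kghr^2/100$. Suppose for a contradiction that $\mathcal E\le kghr^2/100$.

Let $L_j$ consist of $0$ and the vectors $\sqrt d(s-z_j)/r$ for the output centers $s$ in the $j$th ball. If that ball holds more than $100$ centers, set $L_j=\{0\}$ instead. This happens for at most $k/100$ balls. For the points of cluster $j$, any center outside the ball is worse than $z_j$. So for uniformly random $j$ and $i_0$,
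$$\mathbb E\|X_{i_0}-L_j\|^2\le0.03.$$
Let $u\in L_j$ be nearest to $X_{i_0}$. Then $\mathbb E\|u-p\|\le\sqrt{0.03}+0.1$, which gives $\mathbb E\langle u,p\rangle\ge1/2$. Given the samples, $u$ is independent of $p$, and $p$ has mean $\sum_iX_i/(h+2a)$. Therefore
$$\sum_{i=1}^h\mathbb E\langle u,X_i-p\rangle=2a\,\mathbb E\langle u,p\rangle\ge a.\tag{3}$$

Let $Y_i=\max_{v\in L_j}\langle v,X_i-p\rangle\in[0,6]$. If the $g$ copies of $X_i$ are deleted, the resulting list is independent of $X_i$ given $p$. Hoeffding's inequality and group privacy give
$$\Pr[Y_i>t]\le e^\lambda\big(101e^{-dt^2/18}+g\delta\big).$$
Here $ge^\lambda\delta\le e^{2\lambda}\delta/\epsilon\le\sqrt\delta/\epsilon\le d^{-1/2}$. Integrating the minimum of this bound and $1$ gives
$$\mathbb EY_i\le C_1\sqrt{\lambda/d}.\tag{4}$$
So the left side of (3) is at most $C_1\sqrt c=a/2$, a contradiction. Thus $\mathcal E>kghr^2/100=\Omega_w(k^{1-2/d}\xi/\epsilon)$.

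**Case $d<1/c$.** Now $\xi=O_w(1)$. Take $100k$ disjoint balls of radius $\Omega(k^{-1/d})$ centered in $\mathbb B$, and split them into $k$ groups of $100$. In each group put $g=\lfloor1/\epsilon\rfloor$ points at the center of a random ball, so that $\mathrm{OPT}=0$.

Call a ball *hit* if it contains an output center. At most $k/5$ groups have five or more hit balls. Fix a group and compare with the dataset in which its points are deleted. This shows that, with probability at most $e(0.04+g\delta)<0.14$, the group has at most four hit balls and its chosen ball is one of them. So in expectation more than half the chosen balls are missed, at a total cost of $\Omega(k^{1-2/d}/\epsilon)$. ∎

## 4 Algorithm

This section describes a *trial*, which attempts to improve a public solution $S$. A trial takes time $\beta^{-O(d)}\mathrm{poly}(n,k)$. The dimension is reduced in Lemma 5.5. We use the following notation.

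- $\mathcal E_0=Kk(d+\log k)/\epsilon$, where $K$ is large in terms of $\beta$.
- $m_0=(2c_0+2)/\beta^3$, with $c_0$ from Definition 2.1.
- For the centers $C$ of Step 1, $c(x)$ is the center nearest to $x$, with a fixed rule for ties. Also $r_x=\|x-C\|$ and $n_c=|\{x\in D:c(x)=c\}|$.
- $N_j=|\{x\in D:2^{-j-1}<r_x\le2^{-j}\}|$.
- A *swap* $(Z,U)$, with $Z\subset C$ and $|U|\le|Z|$, stands for the solution $(C\setminus Z)\cup U$.

**Step 1.** Release $F=\max\{0,f(S)+\mathrm{Lap}(1/\epsilon)\}+2\mathcal E_0$. Apply Lemma 2.4, with $\delta=0$, to the Voronoi cells of $S$. Call the resulting centers $C$.

**Step 2.** Form a list of radii. It contains the nonzero distances between points of $C$, and each $2^{-j}$ with $0\le j\le J$ for which $4^{-j}(N_j+\mathrm{Lap}(1/\epsilon))\ge\beta^4F/k$. The candidate set $\mathcal N$ consists of $C$ and a $(\beta^2a/4)$-net of $B(c,4a)\cap\mathbb B$ for every $c\in C$ and every listed radius $a$.

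**Step 3.** Choose uniformly among the option "small" and the distinct numbers $m=\min\{2^i,k\}$ that exceed $m_0$. On "small", select a swap with $|Z|\le m_0$ and $U\subset\mathcal N$ by the $\epsilon$-DP exponential mechanism with score $-f$, and return it.

**Step 4.** Otherwise run Algorithm 1 below to get a fractional solution $y$. If its mass exceeds $k-c_0$, return $C$. If not, return the rounding of $y$ from Claim 4.1.

Algorithm 1 uses the parameters
$$\sigma=\lfloor\beta^3m\rfloor,\qquad\Lambda=\frac F{\beta^5m},\qquad\eta=\beta^6,\qquad T=\Big\lceil\frac k{\eta^2m}\Big\rceil.$$
It first releases $\tilde n_c=n_c+\mathrm{Lap}(1/\epsilon)+\Lambda/4$ for each $c\in C$, and sets
$$v_c=\frac\Lambda{\max\{\Lambda,\tilde n_c\}},\qquad\theta_x=\min\big\{1,\max\{r_x^2/\beta^2,\,v_{c(x)}\}\big\}.$$

A *demand* is a pair $(x,t)$ with $x\in D$ and $0\le t\le\theta_x$. It asks for one unit of mass in the ball $B=B(x,\sqrt t)$. Each demand has a set $A\subset C\cap B$ of old centers that count towards it.

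- The demand is *near* if $t\le r_x^2/\beta^2$. Then $A=C\cap B$.
- Otherwise it is *far*, and $A=\{c(x)\}$.

A demand is *active* if $|A|<1/\beta$. An integral sign without limits means summing over $x\in D$ and integrating over the active values of $t$. We write $U(B)$ for the number of elements of $U$ in $B$.

> **Algorithm 1: Private fractional swap**
>
> 1. Give each active demand the price $\pi=1$.
> 2. For $\tau=1,\dots,T$:
>    - (a) Choose $m-\sigma$ candidates $U$ by Lemma 2.5, with budget $\epsilon/T$ and $G(U)=\int\pi\,(1-e^{-\eta U(B)})$. Set $\pi'=\pi e^{-\eta U(B)}$.
>    - (b) Let $b_c=\int\pi'\,\mathbf 1[c\in A]$. Let $Z$ be the $m$ centers of $C$ with the smallest values of $b_c+\mathrm{Lap}(T/(\beta\epsilon))$.
>    - (c) Set $\pi''=\pi'e^{-\eta(|A\setminus Z|-1)}$ and $\pi\leftarrow\min\{1,\pi''\}$. Let $y^\tau$ be the counting measure of $(C\setminus Z)+U$.
> 3. Let $\bar y=\frac1T\sum_\tau y^\tau$ and $y'=(1-\beta)\bar y+\beta\mathbf 1_C$.
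> 4. For each $c$ with $v_c<1$, add mass $e_c=\big(1-y'(B(c,\sqrt{v_c}/2))\big)_+$ at $c$. Return the result $y$.

For each $x$, the price is a step function of $t$ with $O(|\mathcal N|)$ steps, so the integrals can be computed exactly.

The rounding must not look at the data. We arrange this by the metarounding idea of Carr and Vempala [5].

**Claim 4.1.** Given only $C$ and a fractional solution $y$ of mass at most $k-c_0$, one can sample $k$ centers $S'$ such that every $x\in\mathbb B$ satisfies
$$\mathbb E\|x-S'\|^2\le(\rho+O(\beta))\,\ell_x(y)+O(\beta)r_x^2+O_\beta(1/n).$$

*Proof.* Let $X=X(C)$. For $z\in X$, define the loss $\|z-S'\|^2/(\ell_z(y)+1/n)\in[0,n]$. Given a distribution $q$ on $X$, round the weights $q_z/(\ell_z(y)+1/n)$ up to multiples of $\beta/|X|$. Apply Definition 2.1 to the corresponding multiset. This gives at most $k$ centers whose expected $q$-average loss is at most $\rho(1+\beta)$.

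Update $q$ by multiplicative weights for $O(n^2\beta^{-2}\log|X|)$ rounds, and output the solution of a random round. By the standard regret bound, every $z$ has expected loss at most $\rho'=\rho(1+\beta)+\beta$.

For $x\in\mathbb B$, use (2) to pick $z\in X$ within distance $u=\beta r_x+1/n$. Then
$$\big(\mathbb E\|x-S'\|^2\big)^{1/2}\le u+\sqrt{\rho'}\big(\sqrt{\ell_x(y)}+u+n^{-1/2}\big).$$
Now apply (1). ∎

## 5 Utility

We show that a good swap exists (Lemma 5.1), that it can be taken from $\mathcal N$ (Lemma 5.2), and that Algorithm 1 competes with it (Lemma 5.3).

For large $K$, Markov's inequality shows that the following three events hold together with probability $\Omega(1)$. We condition on them until Lemma 5.4.

- $f(S)+\mathcal E_0\le F\le f(S)+3\mathcal E_0$.
- The averaging error in Step 1 is at most $\beta F$.
- The noise variables $\zeta_j$ of Step 2 satisfy $\sum_j4^{-j}|\zeta_j|\le3/\epsilon$.

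In particular $\mathrm{OPT}\le F$ and $f(C)\le2F$. By the choice of $K$, we also have $3/\epsilon\le\beta^4F/k$.

The first lemma combines two known ideas: centers that are not isolated can be deleted cheaply [7], and a Lloyd step locates the isolated ones [18].

**Lemma 5.1.** There is a swap $(Z,U)$ of cost at most $\mathrm{OPT}+O(\beta F)$ with $|Z|-|U|\ge\beta^2|Z|/27-1$.

*Proof.* Let $O$ be optimal, with clusters $O_s$. Each nonempty $O_s$ has mean $s$. Let $R_s$ be the distance from $s$ to the nearest other entry of $O$. Reassigning $O_s$ to that entry costs $q_s=|O_s|R_s^2$ more.

Let $p$ be the largest number such that the $p$ smallest $q_s$ sum to at most $F/\beta$, and put $\tau=F/(p+1)$. All other centers have $q_s>\tau/\beta$. For $V\subset D$, let $\kappa(V)=\sum_{x\in V}(\|x-S\|^2+\|x-O\|^2)$, so that $\kappa(D)\le2F$.

*Most centers are matched.* Call $s$ *fair* if it is not among those $p$ centers and $\kappa(O_s)\le\tau$. At most $3(p+1)$ centers are not fair. A fair $s$ has $|O_s|\,\|s-S\|^2\le2\tau\le2\beta q_s$, and hence $\|s-S\|\le R_s/10$.

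The open balls $B(s,R_s/2)$ are disjoint, and each fair one contains an entry of $S$. So at most $3(p+1)$ fair balls contain two or more entries. Call a fair $s$ *good* if its ball contains exactly one entry of $S$, and the cell $V_s\subset D$ of that entry has $\kappa(V_s)\le\tau$. At most $8(p+1)$ centers are not good.

*Good centers can be replaced by points of $C$.* Let $s$ be good. A data point at distance less than $R_s/5$ from $s$ lies in both $O_s$ and $V_s$. So each $x\in O_s\triangle V_s$ has $\|x-s\|\ge R_s/5$. If such an $x$ is in $V_s$, then also $\|x-S\|\ge\|x-s\|/2$. Therefore
$$h_s:=\sum_{x\in O_s\triangle V_s}\|x-s\|^2\le4\kappa(O_s)+4\kappa(V_s)\le8\tau,\qquad\sum_{s\text{ good}}h_s\le16F.$$
It follows that $|O_s\triangle V_s|\le25h_s/R_s^2\le200\beta|O_s|$, so $|V_s|\ge|O_s|/2$. Since $\sum_{x\in O_s}(x-s)=0$, we also have $\|\sum_{x\in V_s}(x-s)\|\le5h_s/R_s$. Hence
$$|O_s|\,\|\mu(V_s)-s\|^2\le100h_s^2/q_s\le800\beta h_s.$$
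Let $c_s\in C$ be the noisy mean of $V_s$. Serving $O_s$ from $c_s$ adds at most $1600\beta h_s+4|V_s|\,\|c_s-\mu(V_s)\|^2$. Over all good $s$, this sums to $O(\beta F)$.

*Some centers can be deleted.* The $\lfloor\beta^2p\rfloor$ smallest $q_s$ sum to at most $\beta F$. The nearest-neighbor graph on $O$ has out-degree one, so it is $3$-colorable. Thus some set $P$, containing at least a third of these centers, contains none of its members' nearest neighbors. Deleting $P$ and keeping those neighbors costs at most $\beta F$.

Let $W$ be the set of good centers that are not such neighbors. Take $Z=C\setminus\{c_s:s\in W\}$ and $U=O\setminus(W\cup P)$. The cost is as claimed. Moreover $|Z|\le9(p+1)$, so
$$|Z|-|U|=|P|\ge\lfloor\beta^2p\rfloor/3\ge\beta^2|Z|/27-1.\qquad∎$$

**Lemma 5.2.** We have $\log|\mathcal N|=O_\beta(d+\log k)$, and Lemma 5.1 holds with $U\subset\mathcal N$.

*Proof.* Since $\sum_j4^{-j}N_j\le4f(C)\le8F$, at most $k^2+9k/\beta^4$ radii are listed. This bounds $|\mathcal N|$. Every unlisted $2^{-j}$, including those with $j>J$, has $4^{-j}N_j\le2\beta^4F/k$.

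Let $s\in U$, let $c\in C$ be nearest to $s$, and put $R=\|s-c\|$. Let $x$ be a point served by $s$.

Suppose first that a listed radius lies in $[R/4,4R/\beta]$. Move $s$ to a candidate within distance $\beta R\le\beta(\|x-s\|+r_x)$. By (1), the cost of $x$ rises by $O(\beta)(\|x-s\|^2+r_x^2)$.

Otherwise move $s$ to $c$. If $\|x-s\|\ge R/\beta$, the distance of $x$ grows by a factor of at most $1+\beta$. If not, then $r_x\le\|x-c\|\le2R/\beta$, and there are two cases.

- Suppose $r_x\le R/4$. Then $\|c(x)-c\|\le4R/\beta$. Nonzero distances in $C$ are listed, so $\|c(x)-c\|<R/4$. Hence $\|x-c\|\le R/2\le\|x-s\|$.
- Suppose $r_x>R/4$. Then $x$ is counted in one of $O(\log(1/\beta))$ values $N_j$ with $2^{-j}\in[R/4,4R/\beta]$, all unlisted. It pays at most $64r_x^2/\beta^2$. These points pay $O(\beta F/k)$ in total.

Summing over $s\in U$, the cost rises by $O(\beta F)$. ∎

**Lemma 5.3.** Suppose the swap of Lemma 5.2 has $|Z|>m_0$. Then for one of the choices of $m$, with probability $\Omega(\beta)$, Algorithm 1 returns $y$ of mass at most $k-c_0$ with $\sum_{x\in D}\ell_x(y)\le\mathrm{OPT}+O(\beta F)$.

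*Proof.* *The comparison swap.* Let $S^*=(C\setminus Z)\cup U$. Let $m$ be the least power of two that is at least $2|Z|$, or $k$ if that is smaller. Adding a center of $C\setminus Z$ to both $Z$ and $U$ does not change $S^*$. For each $c\in Z$, do this to the point of $S^*$ nearest to $c$, unless it is already in $U$. Then do it to further centers until $m$ are closed.

The resulting swap $(Z^*,U^*)$ satisfies
$$|Z^*|=m,\qquad|U^*|\le m-\beta^2m/108+1\le m-\sigma,\qquad\|c-U^*\|=\|c-S^*\|\ \text{ for }c\in Z^*.$$

*Measures of sets of demands.* Since $\Lambda\ge K\log k/\epsilon$, with probability at least $1/2$ every $c$ has $n_c\le\tilde n_c\le n_c+\Lambda/2$. Condition on this. Then
$$n_cv_c\le\Lambda,\qquad\text{and}\qquad n_cv_c\ge\Lambda/2\ \text{ if }v_c<1.\tag{5}$$
The near demands have measure at most $2F/\beta^2$. The far demands of any one center have measure at most $\Lambda$. So the total measure is at most $3k\Lambda$.

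Let $\mathcal T$ be the set of active demands with $A\subset Z^*$. Its measure is $|\mathcal T|\le2F/\beta^2+m\Lambda\le3F/\beta^5$. Let $\mathcal T_0\subset\mathcal T$ consist of those with $U^*(B)=0$.

A near demand in $\mathcal T_0$ has $\sqrt t<\|x-S^*\|$. A far demand in $\mathcal T_0$ has $c(x)\in Z^*$, so
$$\sqrt t<\|x-U^*\|\le2r_x+\|x-S^*\|\le2\beta\sqrt t+\|x-S^*\|.$$
Hence
$$|\mathcal T_0|\le(1-2\beta)^{-2}f(S^*)\le\mathrm{OPT}+O(\beta F).\tag{6}$$

*One round.* Fix the history before a round, and put $a=|A\setminus Z|-1$. Near demands have $|a|\le1/\beta$. Far demands have $a=-1$ if $c(x)\in Z$, and $a=0$ otherwise. So $\int a^2\le2F/\beta^4+m\Lambda\le3F/\beta^5$. Using $e^{-\eta a}\le1-\eta a+\eta^2a^2$,
$$\int(\pi''-\pi)\le-G(U)+\eta\int\pi'\,(1-|A\setminus Z|)+3\eta\beta F.\tag{7}$$

The integral on the right equals $\int\pi'(1-|A|)+\sum_{c\in Z}b_c$. In expectation, the noisy choice of $Z$ is worse than $Z^*$ by at most $O_\beta(mT\log k/\epsilon)$. The error in Lemma 2.5 is $O_\beta(mT(d+\log k)/\epsilon)$. Since $mT=O_\beta(k)$, both errors are at most $\eta\beta F$ for large $K$. Thus
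$$\mathbb E\int\pi'(1-|A\setminus Z|)\le\mathbb E\int\pi'(1-|A\setminus Z^*|)+\beta F\le\mathbb E\int_{\mathcal T}\pi'+\beta F.$$
Also $G(U+U^*)-G(U)=\int\pi'(1-e^{-\eta U^*(B)})$, so Lemma 2.5 gives
$$\mathbb EG(U)\ge\eta(1-2\eta)\,\mathbb E\int_{\mathcal T\setminus\mathcal T_0}\pi'-\eta\beta F.$$
Substitute these into (7), and use $\pi'\le1$ and (6):
$$\mathbb E\int(\pi''-\pi)\le\eta\big(|\mathcal T_0|+2\eta|\mathcal T|+5\beta F\big)\le\eta\big(\mathrm{OPT}+O(\beta F)\big).\tag{8}$$

*All rounds.* Fix an active demand. The function $\psi(\pi)=\pi-\ln\pi$ is minimized at the initial price $1$, and capping the price does not increase it. Since $A\subset B$, round $\tau$ raises $\psi$ by at most $(\pi''-\pi)+\eta(y^\tau(B)-1)$. Summing over the rounds gives $\eta T(1-\bar y(B))\le\sum_\tau(\pi''-\pi)$. By telescoping, the last sum is also at least $-1$. Therefore
$$\eta T\,(1-\bar y(B))_+\le1+\sum_\tau(\pi''-\pi).$$
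Integrate this and apply (8):
$$\mathbb E\int(1-\bar y(B))_+\le\frac{3k\Lambda}{\eta T}+\mathrm{OPT}+O(\beta F)\le\mathrm{OPT}+O(\beta F).$$
By Markov's inequality, with probability $\Omega(\beta)$ the integral exceeds this bound by at most $\beta F$. Assume it does not exceed it by more.

*Repair.* Let $\hat\ell_x=\int_0^{\theta_x}(1-y'(B))_+\,dt$. Inactive demands have $y'(B)\ge\beta|A|\ge1$. By convexity on the active ones,
$$\sum_x\hat\ell_x\le\int(1-\bar y(B))_++\beta f(C)\le\mathrm{OPT}+O(\beta F)\le2F.$$
If $\theta_x<1$, then $y$ has a unit of mass within distance $r_x+\sqrt{v_{c(x)}}/2\le\sqrt{\theta_x}$ of $x$. So $\ell_x(y)\le\hat\ell_x$ for every $x$, which proves the cost bound.

Now let $v_c<1$ and $c(x)=c$. Either $r_x^2\ge v_c/16$, or $B(x,\sqrt t)\subset B(c,\sqrt{v_c}/2)$ for all $t\le v_c/16$. In both cases $e_cv_c/16\le\hat\ell_x+r_x^2$. Summing over $x$ and using (5),
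$$\sum_ce_c\le128F/\Lambda=128\beta^5m\le\sigma/4.$$
So $y$ has mass at most $k-(1-\beta)\sigma+\sigma/4\le k-\sigma/2\le k-c_0$. ∎

Give each trial the score $-f(\text{output})+\mathrm{Lap}(1/\epsilon)$. The *improvement procedure* repeats trials as in Lemma 2.3, with the stopping probability fixed in the next proof.

**Lemma 5.4.** The improvement procedure returns $S'$ with
$$\mathbb E\min\{f(S),f(S')\}\le\rho\,\mathrm{OPT}+O(\beta)f(S)+O(\mathcal E_0).$$
If $m_0$ is replaced by $k$, this holds with $\rho=1$.

*Proof.* Step 3 makes the right choice with probability $\Omega(1/\log k)$. If $|Z|\le m_0$, then with probability at least $1/2$ the exponential mechanism loses only $O(k\log(k|\mathcal N|)/\epsilon)\le\beta F$. If $|Z|>m_0$, apply Lemma 5.3, Claim 4.1 and Markov's inequality. In either case, with probability at least $p_0=\Omega(\beta^2/\log k)$, a trial has cost at most $\rho\,\mathrm{OPT}+O(\beta)(f(S)+\mathcal E_0)$.

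Let the stopping probability be $\beta p_0$. Then all trials fail with probability at most $\beta$. The largest absolute score noise has expectation $O(\log(1/(\beta p_0))/\epsilon)=O(\mathcal E_0)$. This proves the bound. When $m_0=k$, only the first case occurs, and no rounding is needed. ∎

**Lemma 5.5.** There is $d'=O_\beta(\log k)$ with the following property. A private algorithm for dimension $d'$ with constant ratio $a$ and regular error $\mathcal E$ yields one for any dimension $d$, with ratio $(1+O(\beta))a$ and error $O(\mathcal E+k\xi/\epsilon)$. The reduction makes $J$ calls and takes polynomial time.

*Proof.* Let $\Pi\in\mathbb R^{d'\times d}$ have independent $N(0,1/d')$ entries, and let $O$ be optimal for $D$. Write $u_x=x-s$, where $s\in O$ is nearest to $x$. For large enough $d'=O_\beta(\log k)$, each of the following holds with probability at least $1-\beta$.

- $\Pi$ preserves the cost of every partition of $D$ into $k$ parts within a factor $1\pm\beta$. This is the theorem of Makarychev, Makarychev and Razenshteyn [17].
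- $\|\Pi s\|\le1$ for all $s\in O$, by Gaussian concentration.
- $\sum_x(\|\Pi u_x\|-\|u_x\|)^2\le\beta^2\mathrm{OPT}$, since the sum has mean at most $2\,\mathrm{OPT}/d'$.

Project each $\Pi x$ onto $B(0,2)$. On these events, $\Pi x$ moves by at most $(\|\Pi u_x\|-\|u_x\|)_+$. So the square root of the cost of any partition changes by at most $\beta\sqrt{\mathrm{OPT}}$, and all partition costs are still preserved within $1\pm O(\beta)$.

Run the given algorithm on the rescaled images. Pull its Voronoi partition back to $\mathbb B$ and apply Lemma 2.4, giving each of the two stages half the budget. For any $S$, the output $S'$ satisfies
$$\mathbb E\min\{f(S),f(S')\}\le(1+O(\beta))a\,\mathrm{OPT}+3\beta f(S)+O(\mathcal E+k\xi/\epsilon).$$
Now apply Lemma 2.6. ∎

## 6 Privacy

**Lemma 6.1.** The improvement procedure is $21\epsilon$-DP.

*Proof.* Each of the following is $\epsilon$-DP given the earlier releases: $F$, the centers $C$, the noisy values $N_j$, and the score. The option "small" costs a further $\epsilon$. In the other branch, the counts $\tilde n_c$ cost $\epsilon$.

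In Algorithm 1, the demands and prices of a point $x$ depend only on $x$ and on released values. The demands of $x$ have measure at most $1$ and prices at most $1$. So the contribution of $x$ to $G$ meets the hypotheses of Lemma 2.5, and line (a) is $(\epsilon/T)$-DP. Active demands have $|A|<1/\beta$, so $(b_c)_c$ has $\ell_1$ sensitivity at most $1/\beta$, and line (b) is $(\epsilon/T)$-DP. Everything else is post-processing.

A scored trial is therefore $7\epsilon$-DP, whether or not the events of Section 5 hold. Lemma 2.3 completes the proof. ∎

*Proof of Theorem 1.1.* Rescale $\epsilon$ by $21$. In dimension $d'$, Lemmas 5.4, 6.1 and 2.6 give an $\epsilon$-DP algorithm with ratio $\rho+O(\beta)$ and error $O_\beta(k\log k/\epsilon)$. It runs in expected polynomial time, because $\beta^{-O(d')}=k^{O_\beta(1)}$. Apply Lemma 5.5, and take $\beta$ small in terms of $\alpha$ and $\rho$.

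With $m_0=k$, the ratio is $1+O(\beta)$. Step 3 then enumerates $(k\log n)^{O_\beta(k)}\le k^{O_\beta(k)}n$ swaps. ∎

## 7 Two variants

### 7.1 Low dimension

We run the private greedy separately at each scale, in the spirit of [6]. We then release the weights through a hierarchy of noisy counts, as in work on private synthetic data [13].

*Proof of Theorem 1.2.* We give a procedure for Lemma 2.6, with input $S$. Let $I=\lfloor(\log_2k)/d\rfloor$ and $a_i=C_02^{-i}$. Let $G_i$ be an $a_i$-net of $\mathbb B$ with at most $2^{id}$ points. Put $H=S\cup G_I$, so that $|H|\le2k$.

Let $J'=I+\lceil\log_2(C_0n)\rceil$. For $I\le j<J'$, let $D_j=\{x\in D:a_{j+1}<\|x-H\|\le a_j\}$, and let $D_{J'}$ hold the remaining points. Write $f_j$ for the cost on $D_j$.

*Candidates.* For $j<J'$, let $\mathcal N_j$ be the union of $\beta a_j$-nets of $B(u,2a_j)\cap\mathbb B$ over $u\in H$. Then $\log(2+|\mathcal N_j|/k)=O_\beta(d)$. A center of an optimal solution $O$ can improve on $H$ for a point of $D_j$ only if it lies within $2a_j$ of $H$. Rounding these centers gives $U^*\subset\mathcal N_j$ with
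$$f_j(H\cup U^*)\le2f_j(O)+8\beta^2f_j(S).$$

Start with $C_j=H$. Enlarge it by $O(\log(1/\beta))$ calls to Lemma 2.5 on $D_j$, with $m=k$, total budget $\epsilon/2$, and
$$g_x(U)=\big(\|x-C_j\|^2-\|x-(C_j\cup U)\|^2\big)/a_j^2.$$
Take $\eta=\ln2$ in that lemma. Each call then multiplies the expected excess of $f_j(C_j)$ over $f_j(H\cup U^*)$ by at most $2/3$, up to an error of $O_\beta(kda_j^2/\epsilon)$. The sets $D_j$ are disjoint, so all the calls together are $(\epsilon/2)$-DP. With $C_{J'}=H$,
$$\mathbb E\sum_jf_j(C_j)\le2\,\mathrm{OPT}+O(\beta)f(S)+O_\beta(k^{1-2/d}d/\epsilon).\tag{9}$$
Move each point of $D_j$ to its nearest point of $C_j$. This gives a measure $\nu_0$ on the disjoint union of the sets $C_j$.

*Weights.* Define nested partitions $\mathcal P_0,\dots,\mathcal P_{J'+1}$ of this union.

- For $i\ge I$, the points of the sets $C_j$ with $j<i$ are singletons. The other points are grouped by their nearest point of $H$, which is the group's anchor.
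- For $i<I$, merge the parts of $\mathcal P_{i+1}$ whose anchors have the same nearest point of $G_i$. That point is the new anchor.

By induction, parts of $\mathcal P_i$ have diameter at most $4a_i$. There are at most $2^{id}$ parts if $i<I$, and $O_\beta(k(i-I+1))$ otherwise.

Release the masses $\nu_0(P)$ for $P\in\mathcal P_i$ by the Laplace mechanism, with budgets proportional to $2^{-|i-I|/2}$ that sum to $\epsilon/2$. By linear programming, find a nonnegative measure $\nu$ closest to these releases in the norm $\|z\|_*=\sum_i4^{-i}\sum_{P\in\mathcal P_i}|z(P)|$. Then $\|\nu-\nu_0\|_*$ is at most twice the norm of the noise. Since $d\ge3$,
$$\mathbb E\|\nu-\nu_0\|_*\le\frac{O_\beta(1)}\epsilon\Big(\sum_{i<I}2^{i(d-2)+(I-i)/2}+\sum_{i\ge I}4^{-i}k(i-I+1)2^{(i-I)/2}\Big)=O_\beta\Big(\frac{k^{1-2/d}}\epsilon\Big).$$

Match the mass of $\nu$ to that of $\nu_0$ within parts, from the finest level to the coarsest. The mass first matched at level $i$ is at most $\sum_{P\in\mathcal P_{i+1}}|(\nu-\nu_0)(P)|$, and it travels at most $4a_i$. The unmatched mass is at most $\|\nu-\nu_0\|_*$. So the cost of any solution on either measure is at most twice its cost on the other, plus $O(\|\nu-\nu_0\|_*)$.

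A constant-factor approximation for $\nu$, such as [14], therefore costs $O(\mathrm{OPT}+\sum_jf_j(C_j)+\|\nu-\nu_0\|_*)$ on $D$. By (9), Lemma 2.6 applies for a small absolute constant $\beta$. The running time is polynomial because $2^d\le k$. ∎

### 7.2 An arbitrary non-private algorithm

We run the non-private algorithm on a small sample, and replace the sampled points one at a time by privately chosen ones. Similar hybrid arguments turn refutation algorithms into learners [15, 22].

*Proof of Theorem 1.5.* By Lemmas 2.6 and 5.5, it suffices to improve a given $S$ in dimension $O_\beta(\log k)$. Define $c(x)$, $r_x$ and $n_c$ relative to $S$. Let $X=X(S)$ and $L=\log(k\log n)$, so that $\log|X|=O_\beta(L)$.

Let $m=\lceil K'kL\rceil$ and $\mathcal E_1=Km^{5/2}L\sqrt{\ln(1/\delta)}/\epsilon$, with $K,K'$ large in terms of $\beta$. Release $F$ as in Step 1, with $\mathcal E_1$ in place of $\mathcal E_0$. Move each data point to its nearest point of $X$. Then release $\tilde n_c=\max\{0,n_c+\mathrm{Lap}(1/\epsilon)\}+2\beta F/k$.

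With probability at least $1-\beta$, the original data satisfy $f(S)+\mathcal E_1\le F\le f(S)+3\mathcal E_1$, and every $c$ has $n_c\le\tilde n_c\le n_c+3\beta F/k$. We assume this for the utility analysis. By (1) and (2), moving the data changes $\mathrm{OPT}$ and every $\min\{F,f(S')\}$ by $O(\beta F)$. From now on $f$ refers to the moved data, for which $f(S)\le2F$.

*The sample.* Put
$$p_x=\frac{r_x^2}{4F}+\frac1{2k\tilde n_{c(x)}}\le\frac1{\beta F}.$$
A *slot* holds $x\in D$ with probability $p_x/\max\{1,\sum_{x'\in D}p_{x'}\}$, and is otherwise empty. On the event above, the denominator is $1$. A point $x$ in a slot has weight $1/(mp_x)$.

Let $Y$ consist of $m$ independent slots. We claim that with probability at least $1-\beta$, all solutions $S'\subset X$ satisfy
$$|f_Y(S')-f(S')|\le O(\beta)(f(S')+F).\tag{10}$$
Write $\|x-S'\|^2=(1+\gamma_x)\|c(x)-S'\|^2+h_x$, with $|\gamma_x|\le\beta$ and $|h_x|\le2r_x^2/\beta$. Then $|h_x|/p_x\le8F/\beta$. By Hoeffding's inequality and a union bound over the $|X|^k$ solutions, $Y$ estimates $\sum_xh_x$ within $\beta F$. Since $1/p_x\le2k\tilde n_{c(x)}$, Bernstein's inequality shows that $Y$ estimates each $n_c$ within $\beta\tilde n_c$. Finally, $\sum_c\tilde n_c\|c-S'\|^2=O(f(S')+F)$. This proves (10).

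Let $\mathcal A(Y)$ be the output of the non-private algorithm on $Y$, with each center moved to its nearest point of $X$. By (2), moving a center $s$ to $X$ adds at most $\beta(\|x-s\|+r_x)+1/n$ to its distance from $x$. Apply this both to that output and to an optimal solution. With (10), we get
$$\mathbb E\min\{F,f(\mathcal A(Y))\}\le w\,\mathrm{OPT}+O(\beta F).\tag{11}$$

*Replacing the sample.* For $y_1,\dots,y_i\in X\cup\{\text{empty}\}$, let $\Phi_i(y_1,\dots,y_i)$ be the left side of (11) with the first $i$ slots set to these values. Adding a data point $x$ changes the law of a slot by at most $p_x$ in total variation. So on every dataset, $\Phi_i$ has sensitivity at most $1+m/\beta$.

Choose $y_1,\dots,y_m$ in turn by the exponential mechanism, with score $-\Phi_i$ and budget $\epsilon_0=\Theta(\epsilon/\sqrt{m\ln(1/\delta)})$. Return $\mathcal A(y_1,\dots,y_m)$. By advanced composition, this stage is $(\epsilon,\delta/2)$-DP.

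Since $\Phi_{i-1}$ is an average of the values of $\Phi_i$, some choice of $y_i$ does not increase it. Hence
$$\mathbb E\Phi_m\le\Phi_0+m\cdot O_\beta(mL/\epsilon_0)\le w\,\mathrm{OPT}+O(\beta F).$$
Together with the failure probability $\beta$ above, this is the guarantee that Lemma 2.6 requires.

*Computing the scores.* The random variable in (11) lies in $[0,n]$. So polynomially many simulations estimate all the required scores within $1$, except with probability $\min\{\beta,\delta/10\}$. Consider the ideal mechanism that clips each estimate to within $1$ of its true value. Its scores on neighboring datasets differ by at most $3+m/\beta$, and we calibrate to this sensitivity. The real mechanism is within $\min\{\beta,\delta/10\}$ of the ideal one in total variation. It is therefore $(\epsilon,\delta)$-DP, with the same utility bound.

The releases of $F$ and the counts cost a further $2\epsilon$. Rescaling $\epsilon$ completes the proof. ∎
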